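\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\de}{\mathrm{d}}
\newcommand{\El}{\mathcal{L}}

\title{Finite time blow-up in the three-dimensional Broadwell model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct nonnegative solutions to the six-velocity Broadwell model on $\R^3$ that become unbounded in finite time. The initial data are compactly supported and H\"older continuous with every exponent below one, and the singularity forms at a single point. Hence, in three space dimensions, bounded data for a discrete Boltzmann equation need not yield a global, locally bounded solution, despite the conservation laws and the $H$-theorem. Every nonlinear term in the model is a product of components with different velocities. Pointwise estimates show that such a term is negligible for any component that crosses its support quickly. Our proof arranges an infinite cascade of collisions between thin pulses, in which all loss terms are negligible for this reason, while one gain term per collision is resonant.
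\end{abstract}

\section{Introduction}

We consider the Broadwell model
\begin{align}
\partial_t f_i^\pm \pm \partial_{x_i} f_i^\pm = Q_i(P) := P_{i+1}+P_{i+2}-2P_i, \qquad P_i = f_i^+f_i^-, \qquad t\ge0,\ x\in\R^3, \label{BW}
\end{align}
where $i=1,2,3$ is read modulo $3$ and $f_i^\pm\ge0$ is the density of particles with velocity $\pm e_i$. We ask whether a solution with bounded initial data stays bounded on finite time intervals.

System~\eqref{BW} was introduced in~\cite{BRO} and is the standard example of a discrete Boltzmann equation~\cite{GAT,PLIL}. It conserves mass, momentum and energy, and it dissipates the entropy $\sum\int f_i^\pm\log f_i^\pm$. If the data depend on one space variable only, then bounded solutions exist globally, whatever their size~\cite{TAR,BEA,BON1}. Whether this persists in several space dimensions is a long-standing question, see~\cite{PLIL,BRFO}. To the best of our knowledge, finite time blow-up has not been established for any discrete velocity model with conservation laws and an $H$-theorem.

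In this paper we show that the answer for~\eqref{BW} is negative.

\subsection{The effect of different velocities}

One can regard~\eqref{BW} as a reaction-advection system with quadratic nonlinearities. De Rijk and Schneider~\cite{DRS} studied such systems on the line, with diffusion. They showed that \emph{mix-terms}, i.e.~products of components with different velocities, do not affect the decay of small solutions, even when power counting marks them as dangerous. The reason is that two such components overlap only briefly. To capture this, they bound each component pointwise by a weight that travels with it.

All nonlinear terms in~\eqref{BW} are mix-terms. In several space dimensions, however, two kinds of interaction must be distinguished. We call $P_i$ \emph{transversal} for a component if the characteristics of that component cross the support of $P_i$ quickly, and \emph{resonant} if they travel along it. Resonance can occur because the intersection of two oblique fronts may move with a third velocity.

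We use the principle of~\cite{DRS} to switch off the terms that oppose growth. We choose the data so that the loss terms are transversal, and hence harmless, while a gain term is resonant.

\subsection{Main result}

By a \emph{solution} we mean a continuous function that satisfies~\eqref{BW} after integration along characteristics, and that is bounded on $[0,t]\times\R^3$ for each $t$ in its interval of existence.

\begin{theorem}\label{main}
There exist $T\in(0,1)$, constants $c,C>0$ and a nonnegative, compactly supported initial condition $f_0$, which lies in $C^{0,\alpha}(\R^3,\R^6)$ for every $\alpha\in(0,1)$, such that the unique solution $f$ to~\eqref{BW} with $f(0)=f_0$ exists on $[0,T)$ and satisfies
\begin{align}
\frac{c}{T-t}\le\|f(t)\|_\infty\le\frac{e^{C\sqrt{|\log(T-t)|}}}{T-t},\qquad t\in[0,T). \label{rate}
\end{align}
Moreover, $\limsup_{t\uparrow T}(T-t)\|f(t)\|_\infty=\infty$, and $f$ is bounded on $[0,T)\times\{|x|\ge\rho\}$ for every $\rho>0$.
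\end{theorem}

\begin{remark}
If $f$ solves~\eqref{BW}, then so does $\lambda f(\lambda t,\lambda x)$. Taking $\lambda$ small gives blow-up from data with arbitrarily small supremum norm. Taking $\lambda$ large gives arbitrarily early blow-up from data with arbitrarily small support and arbitrarily small $L^p$-norm, for any $p<3$. In particular, blow-up also occurs on the three-dimensional torus.
\end{remark}

\begin{remark}
Our initial data are not Lipschitz continuous, and we do not prove blow-up from smooth data. Still, the mollifications of $f_0$ converge uniformly, so by Proposition~\ref{local} their solutions converge uniformly to $f$ on $[0,t]$ for every $t<T$. Thus, even for smooth solutions, there is no a priori bound on $[0,T]$ in terms of the $C^{0,\alpha}$-norm and the support of the data.
\end{remark}

\subsection{Set-up}

The local theory is recalled in~\S\ref{sec:local}. In~\S\ref{sec:ill} we compute a single collision formally and describe the obstacles to iterating it. Theorem~\ref{main} is proved in~\S\ref{sec:proof}, without using any outside results. Some remaining questions are collected in~\S\ref{sec:outlook}.

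\subsection{Earlier work on global existence and blow-up in kinetic models}

In one space dimension, global existence for the Broadwell model was proved by Nishida and Mimura~\cite{NIMI} for small data and by Crandall and Tartar~\cite{TAR} for large data. Beale~\cite{BEA} obtained bounds that are uniform in time, and Bony~\cite{BON1} treated general discrete models. These results rest on estimates for products of densities with different velocities. For continuous velocities, large data in one space dimension are handled in~\cite{BCP} for truncated kernels, and recently by Zhu~\cite{ZHU} for hard spheres.

In several dimensions, global bounded solutions are known near vacuum and near equilibrium, see for instance~\cite{BON2,KAW}. If the transport terms in~\eqref{BW} are replaced by diffusion, then large solutions are global in every dimension~\cite{CGV}.

The closest earlier work is the following. Illner~\cite{ILL} showed that, in several dimensions, the supremum of the data does not control the solution uniformly in time. Illner and Shinbrot~\cite{ILSH} proved blow-up after \emph{deleting} the loss terms. Bressan and Fonte~\cite{BRFO} studied the four-velocity model in the plane. They excluded self-similar blow-up, bounded the possible rates and discussed a blow-up scenario without proving that it occurs. The idea of feeding one density along its own characteristic is not ours; compare these three papers. The strategy of a mechanism that reproduces itself at smaller scales is familiar from Tao's work on an averaged Navier--Stokes equation~\cite{TAO}. The new point here is that such a mechanism can be sustained in the unmodified system~\eqref{BW}.

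Two recent preprints concern continuous velocities in three dimensions: blow-up for very hard potentials~\cite{JSW} and nonuniqueness of finite-entropy solutions for hard spheres~\cite{OAI}.

\section{Local existence and uniqueness}\label{sec:local}

We record the standard local theory.

\begin{proposition}\label{local}
Let $f_0$ be bounded, continuous and nonnegative. Then~\eqref{BW} has a unique solution with $f(0)=f_0$ on a maximal interval $[0,T)$. It is nonnegative and, on compact subintervals, depends continuously on $f_0$ in the supremum norm. If $T<\infty$, then $\|f(t)\|_\infty\ge c/(T-t)$ for an absolute constant $c>0$.
\end{proposition}

\begin{proof}
Add $\lambda f_i^\pm$ to both sides of~\eqref{BW}, with $\lambda=4\|f_0\|_\infty$. The new right-hand side is nonnegative whenever $0\le f\le2\|f_0\|_\infty$. Integration along characteristics therefore gives a contraction on this set of functions, on a time interval of length $c/\|f_0\|_\infty$. This yields existence, nonnegativity and the lower bound. Gronwall's inequality gives continuous dependence, as well as uniqueness among solutions of arbitrary sign.
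\end{proof}

\section{Illustration of the main ideas}\label{sec:ill}

This section is formal and is not used in the proof. Put
\[
\xi=x_1+x_2+x_3-t,\qquad \xi'=-x_1+x_2+x_3-t,
\]
and take lengths $h\le h'\ll L'\ll L$. Inside the tube $|x_2|\le L$, $|x_3|\le L'$ we let two pulses collide. The \emph{tracer} is $f_1^+=B$ on $|\xi|\le h$, and the \emph{catalyst} is $f_1^-=A$ on $|\xi'|\le h'$. Their product equals $AB$ on the intersection of the two slabs.

This product is transversal for both pulses, which lose fractions of order $Ah'$ and $Bh$, respectively. It is also transversal for $f_2^-$, which only reaches the size $ABh$. It is resonant for $f_2^+$, since $\xi$ and $\xi'$ are constant along the characteristics of $f_2^+$. So $f_2^+$ reaches the size $ABL$, and loses only a fraction $ABhL$ of it to $f_2^-$. If
\[
Ah'\ll1\ll AL,\qquad ABhL\ll1,
\]
the collision thus emits a copy of the tracer that is amplified by the factor $AL$. The copy has the same thickness $h$. It travels along the $x_2$-axis, in a tube with sides $L'$ and $h'$. This is the shape needed for a further collision, at a smaller scale and with the axes permuted cyclically.

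We want to repeat this, using amplified tracers as the later catalysts. There are three obstacles.
\begin{enumerate}
\item Catalysts must become thinner as they become denser, but a collision does not reduce the thickness. We therefore put a whole train of ever thinner pulses into the data. The $n$-th pulse is amplified in all generations $j<n$ and serves as catalyst in generation $n$. We need eight trains, one for each face of the backward cone $|x_1|+|x_2|+|x_3|\le -t$ of the blow-up point.
\item Two catalysts must not meet each other, and the by-products of a collision must not collide again. We achieve this by giving half of the pulses two humps, which shifts the tubes against each other.
\item Errors in amplitude are multiplied in every generation. We correct them by adjusting the initial amplitudes, one pulse after the other.
\end{enumerate}

\section{Proof of Theorem~\ref{main}}\label{sec:proof}

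We fix a smooth function $\chi$ that is positive on $(-1,1)$, vanishes elsewhere and satisfies $\int\chi^4=1$. The first generation carries a large index $N$, which is increased finitely many times below. Constants $C$, and those implicit in $O(\cdot)$, depend on $\chi$ only. An integer that labels a coordinate, a sign or a component is read modulo $3$.

\subsection{Plan of proof}

We shift time so that the blow-up happens at $t=0$. For $n\ge j$ we set
\[
d_j=e^{-j^2},\quad w_j=e^{-(j+3/2)^2},\quad A_j=\frac1{j^2w_j},\quad \Lambda_j=\frac{A_jw_{j-2}}2,\quad B_{n,j}=\frac{A_n}{\Lambda_j\cdots\Lambda_{n-1}},
\]
so that $B_{j,j}=A_j$. Pulse $n$ will have distance about $d_n$ to its face of the cone, thickness $w_n$, and amplitude $B_{n,j}$ in generation $j$. A direct computation gives, for large $j$,
\begin{align}
w_j\le e^{-j}d_{j+1},\qquad d_{j+2}\le e^{-j}w_j,\qquad \Lambda_j=\frac{e^{4j+2}}{2j^2},\qquad \frac{B_{n+1,j}}{B_{n,j}}\le2n^2e^{2-2n}\le\frac12. \label{scales}
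\end{align}

For $\sigma\in\{\pm1\}^3$, let $\sigma^j$ be the vector obtained by changing the sign of $\sigma_j$, and put $\xi_\sigma=\sigma\cdot x-t$. The function $\xi_\sigma$ is constant along the characteristics with velocities $\sigma_ie_i$. It decreases at rate $2$ along those with velocities $-\sigma_ie_i$.

The set of hump positions of pulse $n$ in train $\sigma$ is
\[
Z_n^\sigma=\{d_n\}\ \text{ if }\sigma_{n+1}=1,\qquad Z_n^\sigma=\{d_n-d_{n+1},\,d_n+d_{n+1}\}\ \text{ if }\sigma_{n+1}=-1 .
\]
We put $m_n^\sigma=\min Z_n^\sigma$ and
\[
\chi_n^\sigma(\xi)=\sum_{z\in Z_n^\sigma}\chi\Big(\frac{\xi-z}{w_n}\Big),\qquad S_n^\sigma=Z_n^\sigma+[-w_n,w_n],\qquad J_n^\sigma=m_n^\sigma+[-2w_n,2w_n].
\]
\emph{These objects depend on $\sigma$ only through $\sigma_{n+1}$}, and the two possible intervals $J_n^\sigma$ are disjoint. We also write $S^\sigma_{>j}=\{0\}\cup\bigcup_{n>j}S_n^\sigma$, which is a compact subset of $[0,2d_{j+1}]$.

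With $y_i=-2\sigma_ix_i$, we define for $j\ge N-1$ the \emph{box}
\begin{align}
K_j^\sigma=\big\{(t,x):\ \xi_\sigma\in S^\sigma_{>j},\ \ \xi_{\sigma^j}\in S_j^\sigma,\ \ y_{j-2}\in J_{j-2}^\sigma,\ \ y_{j-1}\in J_{j-1}^\sigma\big\}. \label{box}
\end{align}
All collisions will take place in the boxes with $j\ge N$. The boxes with $j=N-1$ only serve to describe the initial data.

In~\S\ref{sec:geo} we show that particles leaving the boxes cannot collide elsewhere. In~\S\ref{sec:box} we solve~\eqref{BW} in one box. We iterate this in~\S\ref{sec:iter}, choose the initial amplitudes in~\S\ref{sec:tune}, and assemble the solution in~\S\ref{sec:concl}.

\subsection{Estimates on the supports}\label{sec:geo}

We have $y_j=\xi_{\sigma^j}-\xi_\sigma$ and $-2t=2\xi_\sigma+y_{j-2}+y_{j-1}+y_j$. So~\eqref{scales} implies that, in $K_j^\sigma$,
\begin{align}
y_i\in[\tfrac12d_i,2d_i]\quad\text{for }i=j-2,j-1,j,\qquad |2t+d_{j-2}|\le5d_{j-1}. \label{position}
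\end{align}
In particular, the boxes are pairwise disjoint, and generation $j$ lies strictly between the times $t_j:=-d_{j-2}$ and $t_{j+1}$.

A \emph{ray} of a box is a forward half-characteristic that starts in the box. A ray of $K_j^\sigma$ is called \emph{inward} if its velocity is $\sigma_{j+1}e_{j+1}$. Along an inward ray, $\xi_\sigma$, $\xi_{\sigma^j}$, $y_{j-1}$ and $y_j$ are constant. Since $y_j=\xi_{\sigma^j}-\xi_\sigma$, we have there
\[
|y_j-d_j-kd_{j+1}|\le w_j+2d_{j+2}\le\tfrac32w_j,
\]
where the integer $k$ is given by the table
\begin{align}
\begin{array}{c|cc}
 & \xi_\sigma\in S^\sigma_{>j+1} & \xi_\sigma\in S^\sigma_{j+1}\\ \hline
\sigma_{j+1}=1 & 0 & -1\\
\sigma_{j+1}=-1 & -1\text{ or }1 & 0\text{ or }-2
\end{array}\label{table}
\end{align}
As $w_j\le e^{-j}d_{j+1}$, the value of $y_j$ determines $k$. The interval $J_j^\sigma$ corresponds to $k=0$ if $\sigma_{j+1}=1$, and to $k=-1$ otherwise. Hence, on inward rays of $K_j^\sigma$,
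\begin{align}
y_j\in J_j^\sigma\ \Rightarrow\ \xi_\sigma\in S^\sigma_{>j+1},\qquad\quad y_j\in J_j^{\sigma^{j+1}}\ \Rightarrow\ \xi_\sigma\in S^\sigma_{j+1}. \label{match}
\end{align}

\begin{lemma}\label{geo}
\begin{itemize}
\item[(a)] If two rays with opposite velocities meet, then they meet in a box. If they start in the same box, they meet in that box.
\item[(b)] A ray of another box that hits $K_j^\sigma$ is an inward ray of $K_{j-1}^\sigma$ or of $K_{j-1}^{\sigma^j}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that a line in $\R^3$ parallel to $e_a$ meets the spatial projections of two distinct boxes $K_j^\sigma$ and $K_l^\tau$, with $j\le l$. The intervals $[\frac12d_i,2d_i]$ are pairwise disjoint. So, by~\eqref{position}, the two coordinates transversal to $e_a$ identify two common elements of $\{j-2,j-1,j\}$ and $\{l-2,l-1,l\}$, together with the corresponding signs. Thus $\tau\in\{\sigma,\sigma^a\}$, and either $l=j$, or $l=j+1\equiv a$.

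If $l=j$, then $\tau=\sigma^a$. In that case $a\equiv j$ is impossible, because $J_{j-1}^\sigma\cap J_{j-1}^{\sigma^j}=\emptyset$. Likewise $a\equiv j-1$ is impossible, because $J_{j-2}^\sigma\cap J_{j-2}^{\sigma^{j-1}}=\emptyset$. Hence $a\equiv j+1$, and two cases remain:
\[
\text{(i)}\ \ l=j,\ \tau=\sigma^{j+1};\qquad\qquad\text{(ii)}\ \ l=j+1,\ \tau\in\{\sigma,\sigma^{j+1}\}.
\]
In case (i) the boxes lie on opposite sides of the plane $x_a=0$. In case (ii) the second box is closer to this plane than the first.

\emph{Proof of (b).} In case (i) the spatial distance between the boxes is at least $\frac12d_{j-2}$, while their times differ by at most $5d_{j-1}$. So no ray connects them. In case (ii) a connecting ray starts in the earlier box and is inward. Renaming the indices gives (b).

\emph{Proof of (a).} First let both rays start in $K_j^\sigma$. If they are parallel to $e_j$, then one preserves $\xi_\sigma$, the other preserves $\xi_{\sigma^j}$, and both preserve $y_{j-2}$ and $y_{j-1}$. If they are parallel to $e_a$ with $a\not\equiv j$, then the ray with velocity $\sigma_ae_a$ preserves three of the four coordinates in~\eqref{box}. The fourth one is $y_a$, and its value at the meeting point lies between its values at the two starting points. Either way, the meeting point lies in $K_j^\sigma$.

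In case (i) both rays must be inward, and they have the same $k$. By symmetry assume $\sigma_{j+1}=1$. The two rows of~\eqref{table} share only the values $0$ and $-1$. If $k=0$, then at the meeting point
\[
\xi_\sigma\in S^\sigma_{>j+1},\qquad \xi_\tau\in S^\tau_{j+1}=S^\sigma_{j+1},\qquad y_{j-1}\in J_{j-1}^\sigma,\qquad y_j\in J_j^\sigma,
\]
so the point lies in $K_{j+1}^\sigma$. If $k=-1$, the roles of $\sigma$ and $\tau$ are exchanged, and the point lies in $K_{j+1}^\tau$.

In case (ii) the ray of $K_j^\sigma$ must be inward. The other ray has velocity $-\sigma_{j+1}e_{j+1}$, so it preserves $\xi_{\sigma^{j+1}}$, $y_{j-1}$ and $y_j$. Thus three of the four conditions defining $K_{j+1}^\tau$ hold at the meeting point. The fourth condition concerns $\xi_\sigma$ and follows from~\eqref{match}.
\end{proof}

\subsection{Nonlinear estimates in one box}\label{sec:box}

Let $\Sigma_j^\sigma$ be the interior of $\bigcup_{n\ge j}S_n^\sigma$, and let $w(\xi)=w_n$ for $\xi\in S_n^\sigma$. Our pointwise weight for the train in generation $j$ is
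\[
b_j^\sigma(\xi)=\sum_{n\ge j}B_{n,j}\,\chi_n^\sigma(\xi).
\]
It is continuous and positive precisely on $\Sigma_j^\sigma$. It is bounded by $CA_j$, by~\eqref{scales}.

Fix $j\ge N$ and $\sigma$. On $\R^4$ we use the coordinates
\[
\xi=\xi_\sigma,\qquad\xi'=\xi_{\sigma^j},\qquad r=\frac{y_{j-2}-m^\sigma_{j-2}}{w_{j-2}},\qquad s=\frac{y_{j-1}-m^\sigma_{j-1}}{w_{j-1}},
\]
in which $K_j^\sigma=S^\sigma_{>j}\times S_j^\sigma\times[-2,2]^2$. The six components and their transport operators are
\begin{align}
\begin{aligned}
p&=f_j^{\sigma_j}:&&-2\partial_{\xi'}, & q&=f_j^{-\sigma_j}:&&-2\partial_\xi,\\
u_+&=f_{j+1}^{\sigma_{j+1}}:&&-\tfrac2{w_{j-2}}\partial_r,\qquad & u_-&=f_{j+1}^{-\sigma_{j+1}}:&&-2\partial_\xi-2\partial_{\xi'}+\tfrac2{w_{j-2}}\partial_r,\\
v_+&=f_{j+2}^{\sigma_{j+2}}:&&-\tfrac2{w_{j-1}}\partial_s, & v_-&=f_{j+2}^{-\sigma_{j+2}}:&&-2\partial_\xi-2\partial_{\xi'}+\tfrac2{w_{j-1}}\partial_s.
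\end{aligned}\label{ops}
\end{align}
For a continuous $P$ supported in $K_j^\sigma$, let $I_p,I_q,I_{u_\pm},I_{v_\pm}$ be the time integrals of the corresponding $Q_i(P)$ over the backward half-characteristics.

For locally Lipschitz functions of some or all of the variables $\xi,\xi',r,s$, with $\xi$ restricted to the interior of the pulses, we use the norm
\begin{align}
\|F\|=\operatorname*{ess\,sup}\big(|F|+w(\xi)|\partial_\xi F|+w_j|\partial_{\xi'}F|+|\partial_rF|+|\partial_sF|\big). \label{norm}
\end{align}
It is complete and satisfies $\|FG\|\le\|F\|\|G\|$. For tuples we take the maximum over the entries. We put
\[
\Phi(r,s)=\chi(r)^2\chi(s),\qquad M=3\|\Phi\|\big(1+\sup(|\chi|+|\chi'|)\big),\qquad b=\Lambda_j^{-1}b_{j+1}^\sigma=\sum_{n>j}B_{n,j}\chi_n^\sigma .
\]

\begin{lemma}\label{onebox}
Let $g(\xi,r,s)$ be defined on $\Sigma_{j+1}^\sigma\times\R^2$ and $h(\xi',r,s)$ on $\R^3$, with $\|g\|,\|h\|\le M$. Assume that both vanish for $(r,s)\notin[-2,2]^2$, and that $h$ vanishes for $\xi'\notin S_j^\sigma$. Then there is a continuous $P$, supported in $K_j^\sigma$, such that
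\begin{align}
P_j=(bg+I_p)(A_jh+I_q),\qquad P_{j+1}=I_{u_+}I_{u_-},\qquad P_{j+2}=I_{v_+}I_{v_-}. \label{boxeq}
\end{align}
All six integrals are bounded by $CA_{j+1}$, and $|I_q|\le Cj^{-2}A_j$. After leaving the box, $I_{u_+}$ equals
\begin{align}
b_{j+1}^\sigma(\xi)\Big(\int_\R g(\xi,r,s)h(\xi',r,s)\,\de r+R(\xi,\xi',s)\Big),\qquad\text{with }\|R\|\le Cj^{-2}. \label{out}
\end{align}
For fixed $h$, the map $g\mapsto R$ has Lipschitz constant at most $Cj^{-2}$. Moreover, $R(\xi_0,\cdot,\cdot)$ depends only on $h$ and on the values of $g$ for $\xi\ge\xi_0$.
\end{lemma}

\begin{proof}
We look for $P=A_jb(\xi)F$, where $F$ is defined on $\Sigma_{j+1}^\sigma\times\R^3$, has finite norm and vanishes outside the box. Extended by zero, such a $P$ is continuous.

\paragraph*{Components that travel with the weight.} The characteristics of $p$, $u_+$ and $v_+$ preserve $\xi$. So $b(\xi)$ factors out of the integrals, and all derivatives in~\eqref{norm} fall on $F$. By~\eqref{ops}, these characteristics spend times at most $2w_j$, $2w_{j-2}$ and $2w_{j-1}$ in the box. Hence
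\begin{align}
\|I_p/b\|\le Cj^{-2}\|F\|,\qquad\|I_{u_+}/b\|+\|I_{v_+}/b\|\le C\Lambda_j\|F\|. \label{along}
\end{align}

\paragraph*{Components that cross the weight.} Along the characteristics of $q$, $u_-$ and $v_-$, the variable $\xi$ changes at rate $2$. So only the integral of the weight enters. Put $\mu=\sum_{n>j}B_{n,j}w_n$, and note that $\int b\,\de\xi\le C\mu$ and $w(\xi)b(\xi)\le C\mu$. For each of the three integrals $I$ we obtain
\[
|I|+w_j|\partial_{\xi'}I|+|\partial_rI|+|\partial_sI|\le CA_j\mu\|F\|.
\]
We read off $\partial_\xi I$ from the transport equation for $I$, using~\eqref{ops} and $w(\xi)\le w_j$. This gives the same bound for $w(\xi)|\partial_\xi I|$. Therefore
\begin{align}
\|I_q\|+\|I_{u_-}\|+\|I_{v_-}\|\le CA_j\mu\|F\|,\qquad \mu\le\Lambda_j\mu=\sum_{n>j}B_{n,j+1}w_n\le2A_{j+1}w_{j+1}\le2j^{-2}, \label{across}
\end{align}
where we used~\eqref{scales}.

\paragraph*{Final estimate.} Equation~\eqref{boxeq} is the fixed point problem
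\[
F=\Big(\big(g+\tfrac{I_p}b\big)\big(h+\tfrac{I_q}{A_j}\big),\ \tfrac{I_{u_+}}b\tfrac{I_{u_-}}{A_j},\ \tfrac{I_{v_+}}b\tfrac{I_{v_-}}{A_j}\Big)=:(gh,0,0)+\mathcal E(g,F).
\]
The right-hand side vanishes outside the box, by the same-box argument in the proof of Lemma~\ref{geo}(a). The term $\mathcal E$ is polynomial in $(g,F)$. By~\eqref{along} and~\eqref{across}, its norm and its Lipschitz constant are at most $Cj^{-2}$ on the set $\|g\|\le M$, $\|F\|\le2M^2$. For large $N$ the contraction principle yields a unique fixed point in this ball, which is Lipschitz in $g$ with constant $C$.

The bounds on the integrals follow from~\eqref{along},~\eqref{across} and $\Lambda_jb\le CA_{j+1}$. The outgoing value of $I_{u_+}$ is $\frac12w_{j-2}\int Q_{j+1}(P)\,\de r$. This is~\eqref{out} with $R=\int Q_{j+1}(\mathcal E(g,F))\,\de r$, and the estimates on $R$ follow. Finally, $\xi$ never decreases along backward characteristics. So every Picard iterate has the stated dependence on $g$.
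\end{proof}

\subsection{The nonlinear iteration}\label{sec:iter}

Let $\theta=(\theta^\sigma)_\sigma$ be a tuple of functions on the sets $\Sigma_N^\sigma$ with $\|\theta-1\|\le\frac12$. We denote by $U_j^\sigma(\xi,y_{j-2},y_{j-1})$, with $\xi=\xi_\sigma$, the density carried by the inward rays of $K_{j-1}^\sigma$. For $j=N$ we prescribe
\begin{align}
U_N^\sigma=\theta^\sigma(\xi)\,b_N^\sigma(\xi)\,\chi\Big(\frac{y_{N-2}-m_{N-2}^\sigma}{w_{N-2}}\Big)^2\chi_{N-1}^\sigma(\xi+y_{N-1}), \label{data}
\end{align}
which is indeed supported on the inward rays of $K_{N-1}^\sigma$.

Given $U_j^\sigma$, we define for $\xi\in\Sigma_j^\sigma$ and $|r|,|s|\le2$ the normalized profile
\[
g_j^\sigma(\xi,r,s)=\frac{U_j^\sigma(\xi,\ m_{j-2}^\sigma+w_{j-2}r,\ m+w_{j-1}s)}{b_j^\sigma(\xi)},\qquad m=\begin{cases}m_{j-1}^\sigma,&\xi\in S^\sigma_{>j},\\ m_{j-1}^{\sigma^j},&\xi\in S_j^\sigma.\end{cases}
\]
By the support properties in~\S\ref{sec:geo}, it vanishes on the boundary of the square, and we extend it by zero. By~\eqref{match}, the densities that $U_j^\sigma$ and $U_j^{\sigma^j}$ bring into $K_j^\sigma$ are $bg$ and $A_jh$, where
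\begin{align}
g=g_j^\sigma\big|_{\Sigma_{j+1}^\sigma},\qquad h=\chi_j^\sigma(\xi')\,g_j^{\sigma^j}(\xi',r,s). \label{inputs}
\end{align}
Here we used $m_{j-2}^{\sigma^j}=m_{j-2}^\sigma$ and $\chi_j^{\sigma^j}=\chi_j^\sigma$. As long as $\|g_j\|\le3\|\Phi\|$, Lemma~\ref{onebox} applies, and we let $U_{j+1}^\sigma$ be the function~\eqref{out}. In normalized form this reads
\begin{align}
g_{j+1}^\sigma(\xi,r,s)=\chi_j^\sigma(\xi')\int_\R g_j^\sigma(\xi,\rho,r)\,g_j^{\sigma^j}(\xi',\rho,r)\,\de\rho+R(\xi,\xi',r), \label{rec}
\end{align}
for $|r|,|s|\le2$, where now
\[
\xi'=\xi+m_j^\sigma+w_js\ \text{ on }S^\sigma_{>j+1},\qquad\xi'=\xi+m_j^{\sigma^{j+1}}+w_js\ \text{ on }S_{j+1}^\sigma.
\]
This substitution increases the norm~\eqref{norm} at most by a factor $C$, because $w(\xi)\le w_j$.

Both $m_j^\sigma$ and $m_j^{\sigma^{j+1}}+d_{j+1}$ belong to $Z_j^\sigma$. Hence $\chi_j^\sigma(\xi')=\chi(s+\kappa/w_j)$, where $\kappa=\xi$ on $S^\sigma_{>j+1}$ and $\kappa=\xi-d_{j+1}$ on $S_{j+1}^\sigma$. We have $|\kappa|\le2d_{j+2}$ and $w(\xi)\le e^{-j}w_j$. So~\eqref{scales} gives
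\begin{align}
\|\chi_j^\sigma(\xi')-\chi(s)\|\le Ce^{-j}. \label{shift}
\end{align}
In the same way,~\eqref{data} gives
\begin{align}
g_N=\theta\,\big(\Phi+O(e^{-N})\big), \label{start}
\end{align}
where the error does not depend on $\theta$. Here and below, $O(\cdot)$ refers to the norm~\eqref{norm}. The last assertion of Lemma~\ref{onebox} and induction on $j$ yield the following causality property:
\begin{align}
\text{for }n\ge j,\text{ the part of }g_j\text{ on pulse }n\text{ depends only on }\theta\text{ on the pulses }N,\dots,n. \label{causal}
\end{align}

Next we separate the amplitude of a profile from its shape. Define
\[
\bar g(\xi,s)=\int_\R g(\xi,r,s)\chi(r)^2\,\de r,\qquad\langle g\rangle(\xi)=\int_\R\bar g(\xi,s)\chi(s)^3\,\de s,
\]
so that $\bar\Phi=\chi$ and $\langle\Phi\rangle=1$. We write
\[
g_j=G_j\Phi+E_j,\qquad G_j=\langle g_j\rangle,\qquad\langle E_j\rangle=0 .
\]
We call pulse $j$ \emph{tuned} if $G_j^\sigma=1$ on the interior of $S_j^\sigma$ for all $\sigma$.

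\begin{lemma}\label{shape}
Let $n\ge N$ and assume that the pulses $N,\dots,n-1$ are tuned. Then $g_N,\dots,g_n$ are well-defined and satisfy
\[
\|E_j\|\le Cj^{-2},\qquad\|G_j-\theta\|\le C/N,\qquad N\le j\le n.
\]
\end{lemma}

\begin{proof}
We show by induction that
\begin{align}
\|G_j-\theta\|\le C_0\sum_{i=N-1}^{j-1}i^{-2},\qquad\|\bar E_j\|\le C_0j^{-2},\qquad\|E_j\|\le C_1j^{-2}. \label{ind}
\end{align}
We will choose first $C_0$, then $C_1$ and then $N$. The constants $C$ in this proof depend on none of them. For $j=N$ the claim follows from~\eqref{start}.

Assume~\eqref{ind} for some $j<n$. For large $N$ we have $\|G_j\|\le2$, $\|g_j\|\le3\|\Phi\|$ and $C_1^2j^{-4}\le j^{-2}$. In particular, $g_{j+1}$ is defined. Since pulse $j$ is tuned, the second factor in the integral in~\eqref{rec} is $\Phi+E_j^{\sigma^j}$. We expand the product and use~\eqref{out} and~\eqref{shift} to obtain
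\begin{align}
g_{j+1}^\sigma=G_j^\sigma\Phi+\chi_j^\sigma(\xi')\,\chi(r)\Big(\bar E_j^\sigma(\xi,r)+G_j^\sigma(\xi)\bar E_j^{\sigma^j}(\xi',r)\Big)+O(j^{-2}). \label{expand}
\end{align}
The term that is quadratic in $E_j$ has been included in the error.

Now $\xi'$ does not depend on $r$. So the integral of the middle term in~\eqref{expand} against $\chi(r)^2\,\de r$ equals
\[
\chi_j^\sigma(\xi')\Big(\langle E_j^\sigma\rangle(\xi)+G_j^\sigma(\xi)\langle E_j^{\sigma^j}\rangle(\xi')\Big)=0 .
\]
Thus $\bar g_{j+1}=G_j\chi+O(j^{-2})$, which gives
\[
\|G_{j+1}-G_j\|+\|\bar E_{j+1}\|\le Cj^{-2}.
\]
This fixes $C_0$. Returning to~\eqref{expand}, we find $\|E_{j+1}\|\le C(1+C_0)j^{-2}$, which fixes $C_1$.
\end{proof}

\subsection{Choice of the initial amplitudes}\label{sec:tune}

\begin{lemma}\label{tune}
For large $N$ there exists $\theta$ with $\|\theta-1\|\le\frac12$ for which all pulses are tuned.
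\end{lemma}

\begin{proof}
We start from $\theta=1$ and treat the pulses in order. Suppose that the pulses $N,\dots,n-1$ are tuned. By~\eqref{causal} they remain tuned when we change $\theta$ on pulse $n$. Consider the map that replaces $\theta$ by $1-(G_n-\theta)$ on pulse $n$ of all eight trains, and leaves it unchanged elsewhere. By Lemma~\ref{shape}, it preserves the condition $\|\theta-1\|\le\frac12$. A fixed point tunes pulse $n$, so it suffices to show that the map is a contraction.

Let $\theta$ and $\tilde\theta$ differ on pulse $n$ only, and put $\Delta_j=g_j-\tilde g_j$. For $j<n$, the two iterations use the same function $h$ in~\eqref{inputs}, by~\eqref{causal}. By Lemma~\ref{shape}, the profile in $h$ is $\Phi+O(j^{-2})$. So~\eqref{rec},~\eqref{shift} and the Lipschitz bound in Lemma~\ref{onebox} give
\begin{align}
\Delta_{j+1}=\El\Delta_j+O\big(j^{-2}\|\Delta_j\|\big),\qquad(\El g)(\xi,r,s):=\chi(r)\chi(s)\,\bar g(\xi,r). \label{diff}
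\end{align}
One checks directly that
\[
\El^2g=\langle g\rangle\Phi,\qquad\El\Phi=\Phi,\qquad\langle\El g\rangle=\langle g\rangle.
\]
In particular, the powers of $\El$ are uniformly bounded. Summing~\eqref{diff} and using~\eqref{start}, we obtain
\[
\max_{j\le n}\|\Delta_j\|\le C\|\theta-\tilde\theta\|+\frac CN\max_{j\le n}\|\Delta_j\|.
\]
Hence $\|\Delta_j\|\le C\|\theta-\tilde\theta\|$ for large $N$. We now apply $\langle\cdot\rangle$ to~\eqref{diff} and sum again, which yields
\[
\big\|(G_n-\theta)-(\tilde G_n-\tilde\theta)\big\|\le\frac CN\|\theta-\tilde\theta\|.
\]
This is the contraction property, with a constant independent of $n$.

The values of $\theta$ on each pulse are changed only once. By~\eqref{causal}, the resulting $\theta$ tunes all pulses.
\end{proof}

\subsection{Conclusion}\label{sec:concl}

We fix $N$ and $\theta$ as in Lemma~\ref{tune}. Then Lemma~\ref{onebox} applies in every box $K_j^\sigma$ with $j\ge N$. Let $P$ be the sum of the resulting functions. On $[t_N,0)\times\R^3$ we define $f$ as the solution to the linear equations
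\[
\partial_tf_i^\pm\pm\partial_{x_i}f_i^\pm=Q_i(P)
\]
with the following data at time $t_N$. The component $f_N^\pm$ equals the sum of the four functions $U_N^\sigma$ with $\sigma_N=\pm1$, and the other four components vanish. Only finitely many boxes lie before any given time $t<0$. So $f$ is continuous, and bounded on $[t_N,t]\times\R^3$.

\paragraph*{The function $f$ solves~\eqref{BW}.} We must check that $f_i^+f_i^-=P_i$. A component can be nonzero only on rays with its own velocity. So, by Lemma~\ref{geo}(a), both sides vanish outside the boxes. In $K_j^\sigma$, Lemma~\ref{geo}(b) shows that the only contributions from outside are $U_j^\sigma$ and $U_j^{\sigma^j}$. By~\eqref{inputs}, the six components there are $bg+I_p$, $A_jh+I_q$, $I_{u_\pm}$ and $I_{v_\pm}$. The required identity is then~\eqref{boxeq}.

\paragraph*{Regularity of the initial data.} The data~\eqref{data} are compactly supported, and they are nonnegative because $\theta\ge\frac12$. The part belonging to pulse $n$ is bounded by $CB_{n,N}$ and has Lipschitz constant at most $CB_{n,N}/w_n$. So its $C^{0,\alpha}$-norm is at most $CB_{n,N}w_n^{-\alpha}$. As $n\to\infty$,~\eqref{scales} gives
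\[
\log B_{n,N}\le-n^2+O(n\log n),\qquad\log w_n^{-1}=n^2+O(n).
\]
Hence these norms are summable for every $\alpha<1$. By Proposition~\ref{local}, $f$ is the unique solution with these data, and it is nonnegative.

\paragraph*{Blow-up.} Take a point of $K_j^\sigma$ with $\xi'\in Z_j^\sigma$ and $r=s=0$. Lemmas~\ref{onebox} and~\ref{shape} give at this point
\[
f_j^{-\sigma_j}=A_j\big(\chi(0)^4+O(j^{-2})\big).
\]
By~\eqref{position} its time satisfies $|t|\ge\frac14d_{j-2}$, and $A_jd_{j-2}\ge2\Lambda_j\to\infty$. So $\limsup_{t\uparrow0}|t|\,\|f(t)\|_\infty=\infty$, and $t=0$ is the maximal time of existence. The lower bound in~\eqref{rate} follows from Proposition~\ref{local}.

\paragraph*{Upper bounds.} For $t\in[t_j,t_{j+1}]$, Lemma~\ref{onebox} yields $\|f(t)\|_\infty\le C\sum_{l=N-1}^{j}A_{l+1}\le CA_{j+1}$. Therefore
\[
|t|\,\|f(t)\|_\infty\le CA_{j+1}d_{j-2}\le Ce^{9j},\qquad\text{while}\qquad\sqrt{|\log|t||}\ge j-2 .
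\]
This proves the upper bound in~\eqref{rate}. By~\eqref{position}, the rays of generation $j$ stay in $|x|\le Cd_{j-2}$ for $t<0$. So only finitely many generations contribute on $|x|\ge\rho$, and $f$ is bounded there.

Shifting time by $T=-t_N=d_{N-2}$ completes the proof of Theorem~\ref{main}. \hfill$\Box$

\section{Future outlook}\label{sec:outlook}

We close with three questions that our construction leaves open.

\paragraph*{Smooth initial data.} The thickness of every pulse is already present at the initial time, and pulse $n$ starts with amplitude $w_n^{1-o(1)}$. This is why our data just fail to be Lipschitz continuous. A singularity from smooth data seems to require collisions that sharpen the pulses as well as amplify them.

\paragraph*{The plane model.} On each hyperplane $\{\xi_\sigma=\text{const}\}$, the mass of $\sum_if_i^{\sigma_i}$ is conserved. In three dimensions this is an integral over a surface, and a concentrating solution can afford to lose most of it in each generation, as ours does. For the four-velocity model in the plane it is an integral over a line, and it is invariant under scaling. A cascade would then have to be almost lossless, so our proof does not decide the two-dimensional problem studied in~\cite{BRFO}.

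\paragraph*{Continuous velocities.} In~\eqref{BW} a fixed fraction of the collision products has exactly the resonant velocity. For the Boltzmann equation the products are spread over a sphere, and only a small fraction travels with the collision front. It would be interesting to know whether a cascade of the present type can survive this loss.

\end{document}
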